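\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Total $Q$-curvatures of different orders]{Sharp inequalities between total $Q$-curvatures of different orders on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp inequalities of Alexandrov--Fenchel type between the total $Q$-curvatures of two different orders $2t<2s$ of a conformal metric on $\Sph^n$, assuming that the curvature of lower order is nonnegative. The orders are arbitrary real numbers with $0<2t\leq n-2$ and $2t<2s<n+2$. The sharp Sobolev, Beckner--Onofri and reverse Sobolev inequalities of these orders are the limiting case $t=0$. All of this follows from one sharp inequality between two moments of the Lorentz product of independent, identically distributed null vectors.
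\end{abstract}

\maketitle

\section{Introduction and main results}

The conformally invariant Sobolev inequalities on the sphere compare the total $Q$-curvature of a metric with its volume. This paper is about comparing two total $Q$-curvatures with each other.

Let $g_0$ be the round metric and $\sigma$ the uniform probability measure on $\Sph^n\subset\R^{n+1}$. For $s>0$, let $A_{2s}$ be the operator that multiplies spherical harmonics of degree $\ell$ by $\Gamma(\ell+\frac n2+s)/\Gamma(\ell+\frac n2-s)$. For integer $s$ this is the GJMS operator \cite{GrJeMaSp}. Given a metric $g=\rho^2g_0$ with $0<\rho\in C^\infty(\Sph^n)$ and $s\in[0,\frac n2+1)\setminus\{\frac n2\}$, we put
$$
Q_{2s,g}:=\frac{\Gamma(\frac n2-s)}{\Gamma(\frac n2+s)}\,\rho^{-\frac n2-s}A_{2s}\,\rho^{\frac n2-s},
\qquad
\cQ_s[g]:=\int_{\Sph^n}Q_{2s,g}\,\rho^n\,d\sigma .
$$
This is the usual $Q$-curvature of order $2s$, multiplied by a positive constant so that $Q_{2s,g_0}=1$. In particular, $\cQ_0$ is the normalized volume and, for $n\geq3$, $\cQ_1$ is the normalized total scalar curvature. At the critical order $s=\frac n2$ the role of $\cQ_s$ is taken by
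$$
\cB[g]:=\frac1{(n-1)!}\int_{\Sph^n}(\log\rho)\,A_n\log\rho\,d\sigma+2\int_{\Sph^n}\log\rho\,d\sigma .
$$
For $0\leq t<s<\frac n2+1$ and $t<\frac n2$, consider the inequality
\begin{equation}\label{eq:main}
\begin{cases}
\ \cQ_s[g]\geq\cQ_t[g]^{\frac{n-2s}{n-2t}} & \text{if } s<\frac n2,\\[4pt]
\ \cB[g]\geq\frac2{n-2t}\log\cQ_t[g] & \text{if } s=\frac n2,\\[4pt]
\ \cQ_s[g]\leq\cQ_t[g]^{\frac{n-2s}{n-2t}} & \text{if } s>\frac n2.
\end{cases}
\end{equation}
For $t=0$ it holds for every $g$. The first line is then the sharp Sobolev inequality of Lieb \cite{Li}, the second is the inequality of Beckner \cite{Be} (see also \cite{CaLo}), and the third is the reverse Sobolev inequality of Frank, K\"onig and Tang \cite{FrKoTa}.

For $t>0$, inequality \eqref{eq:main} is stronger, because $\cQ_t^{1/(n-2t)}\geq\cQ_0^{1/n}$ by Lieb's inequality. Recently, Ge, Wang and Wei \cite{GeWaWe} proved it for $(s,t)=(2,1)$, $n\geq5$ and metrics of positive scalar curvature. Frank, Ge, Wang and Wei \cite{FrGeWaWe} then removed the sign assumption for this pair. We are not aware of results for any other pair with $t>0$.

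Our first theorem establishes the whole hierarchy for $t\leq\frac n2-1$.

\begin{theorem}\label{main1}
Let $n\geq3$, $0<t\leq\frac n2-1$ and $t<s<\frac n2+1$. If $g=\rho^2g_0$ satisfies $Q_{2t,g}\geq0$, then \eqref{eq:main} holds. Equality holds if and only if
$$
\rho(x)=\frac c{1-\zeta\cdot x}
$$
for some $c>0$ and $\zeta\in\R^{n+1}$ with $|\zeta|<1$.
\end{theorem}

Nothing is assumed about the curvature of order $2s$. For integer orders, the theorem covers all pairs $1\leq t<s\leq\frac{n+1}2$, with the single exception of $(s,t)=(\frac{n+1}2,\frac{n-1}2)$ in odd dimensions. The sign assumption cannot be dropped in general. Without it, for example, $\cQ_3$ admits no bound in terms of $\cQ_4$ when $n\geq16$; see Subsection~\ref{sec:sign}. Proposition~\ref{measures} gives a version of the theorem that is valid for all metrics, namely a sharp Sobolev inequality with respect to an arbitrary measure of finite Riesz energy.

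Theorem \ref{main1} comes from an inequality that contains no derivatives. Let
$$
\cC:=\{X=r(1,x):\ r>0,\ x\in\Sph^n\}\subset\R^{n+2}
$$
be the forward light cone of the Lorentz product $\langle X,Y\rangle=X_0Y_0-\sum_{i\geq1}X_iY_i$. We always write $X=r(1,x)$ and $Y=r'(1,y)$, so that
$$
\langle X,Y\rangle=rr'(1-x\cdot y).
$$
We identify $\Sph^n$ with $\{r=1\}$. Lorentz transformations are understood to preserve $\cC$. For a Borel probability measure $\nu$ on $\cC$ and $\gamma<\frac n2$, let
$$
N_\gamma(\nu):=\left(\iint\langle X,Y\rangle^{-\gamma}\,d\nu(X)\,d\nu(Y)\right)^{1/\gamma},
\qquad
M_\gamma(\nu):=\frac{N_\gamma(\nu)}{N_\gamma(\sigma)} .
$$
For $\gamma=0$ we set $N_0(\nu):=\exp(-\iint\log\langle X,Y\rangle\,d\nu\,d\nu)$. By Jensen's inequality, $N_\gamma$ is nondecreasing in $\gamma$. Our second theorem says that a much more precise statement is true.

\begin{theorem}\label{main2}
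Let $n\geq3$, $1\leq\beta<\frac n2$ and $-1<\alpha<\beta$. Then every Borel probability measure $\nu$ on $\cC$ with $N_\beta(\nu)<\infty$ satisfies
\begin{equation}\label{eq:moments}
M_\alpha(\nu)\leq M_\beta(\nu).
\end{equation}
Equality holds if and only if $\nu$ is the image of $\sigma$ under a Lorentz transformation and a dilation.
\end{theorem}

To see what this contains, let $F$ be a smooth positive probability density on $\Sph^n$, and let $\nu$ be the image of $F\sigma$ under $x\mapsto F(x)^{1/n}(1,x)$. Then $M_\beta(\nu)\to1$ as $\beta\nearrow\frac n2$. The resulting bound $M_\alpha(\nu)\leq1$ is the sharp Hardy--Littlewood--Sobolev (HLS) inequality \cite{Li} if $\alpha>0$. It is the logarithmic HLS inequality \cite{Be,CaLo} if $\alpha=0$, and the reversed HLS inequality \cite{DoZh} if $\alpha<0$. None of these is used in the proof.

To prove Theorem \ref{main2}, we first show by concentration compactness \cite{Lio} that $M_\alpha/M_\beta$ has a maximizer. The two energies of a maximizer define two distributions of mass on the spectrum of the Laplacian on $\Sph^n$. We normalize a center of mass and test the second variation with the coordinate functions. This device goes back to Hersch \cite{He} and was used for the HLS inequality by Frank and Lieb \cite{FrLi}. In our setting it does not determine the maximizer, but yields an inequality between the two spectral distributions. The new ingredient is an inequality in the opposite direction, which comes from the \emph{first} variation toward the measures obtained from the maximizer by the heat flow in the variable $x$. The two inequalities are compatible only for the round measure. The argument needs no regularity of the maximizer and no information about its support.

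\medskip

\emph{Background and open problems.} Inequality \eqref{eq:main} is a counterpart, for $Q$-curvatures, of the inequalities of Guan and Wang \cite{GuWa} between integrals of $\sigma_k$-curvatures. The latter concern operators of second order and are proved by conformal flows. The sign assumption in Theorem \ref{main1} corresponds to the assumption made there that the metric belongs to a positive cone.

For $s>\frac n2$ we pass from Theorem \ref{main2} to Theorem \ref{main1} by a reversed Cauchy--Schwarz inequality. That the reversed HLS inequality implies the reverse Sobolev inequality for $\frac n2<s<\frac n2+1$ was observed by Gong, Yang and Zhang \cite{GoYaZh}. The upper bound on $s$ is natural. For $\frac n2+1<s<\frac n2+2$, the results of \cite{FrKoTa,Li} show that the third line of \eqref{eq:main} holds in the opposite direction.

Two questions remain open. The first is whether our theorems extend to $t>\frac n2-1$, that is, to $\beta<1$. Our proof does not cover this range, because it represents the function $\lambda\mapsto\lambda/(\lambda+(\beta-1)(n-\beta))$ as an average of the functions $1-e^{-\tau\lambda}$. The second is to determine the pairs $(s,t)$ for which the sign assumption in Theorem \ref{main1} can be removed, as in \cite{FrGeWaWe}.

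\section{Preliminaries}

From now on, $\alpha$ and $\beta$ are as in Theorem \ref{main2}.

\subsection{Riesz kernels on the sphere}

Let $P_\ell$ be the projection in $L^2(\sigma)$ onto the spherical harmonics of degree $\ell$, extended to measures in the obvious way. Let $\lambda_\ell=\ell(\ell+n-1)$ be the corresponding eigenvalue of $-\Delta$. For $\gamma<\frac n2$, let $K_\gamma$ be the operator whose kernel with respect to $\sigma$ is $c_\gamma^{-1}(1-x\cdot y)^{-\gamma}$, where
$$
c_\gamma:=\iint(1-x\cdot y)^{-\gamma}\,d\sigma\,d\sigma=2^{-\gamma}\,\frac{\Gamma(n)\,\Gamma(\frac n2-\gamma)}{\Gamma(\frac n2)\,\Gamma(n-\gamma)} .
$$
By the Funk--Hecke formula (see \cite{Be,FrLi}), the eigenvalues of $K_\gamma$ are
$$
\kappa_\ell(\gamma)=\frac{(\gamma)_\ell}{(n-\gamma)_\ell},
\qquad\text{where } (z)_\ell=z(z+1)\cdots(z+\ell-1).
$$
Hence, for $\gamma=\frac n2-s\in(-1,\frac n2)\setminus\{0\}$,
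\begin{equation}\label{eq:inverse}
K_\gamma^{-1}=\frac{\Gamma(\frac n2-s)}{\Gamma(\frac n2+s)}\,A_{2s}.
\end{equation}
For $\ell\geq1$ and $-1<\gamma<\frac n2$ we write
$$
\kappa_\ell(\gamma)=\gamma\,b_\ell(\gamma),
\qquad
b_\ell(\gamma):=\frac{(\gamma+1)_{\ell-1}}{(n-\gamma)_\ell}>0 .
$$
Letting $\gamma\to0$, we see that $b_\ell(0)$ is the $\ell$-th eigenvalue of the kernel $-\log(1-x\cdot y)$. Also, $(n-1)!/b_\ell(0)$ is the $\ell$-th eigenvalue of $A_n$.

Next, we compute the effect of multiplying the kernel by $x\cdot y$. Put
$$
m_\gamma:=(\gamma-1)(n-\gamma),
\qquad\text{so that}\qquad
\lambda_\ell+m_\gamma=(\ell+\gamma-1)(\ell+n-\gamma).
$$
Let $\gamma\in(-1,\frac n2)\setminus\{0\}$. We have $c_{\gamma-1}/c_\gamma=(n-2\gamma)/(n-\gamma)$ and, for $\ell\geq1$, $\kappa_\ell(\gamma-1)=\kappa_\ell(\gamma)\,m_\gamma/(\lambda_\ell+m_\gamma)$. Writing $x\cdot y=1-(1-x\cdot y)$, we find that the kernel $c_\gamma^{-1}(x\cdot y)(1-x\cdot y)^{-\gamma}$ has the eigenvalues
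\begin{equation}\label{eq:shifted}
\frac\gamma{n-\gamma}\quad(\ell=0),
\qquad
\kappa_\ell(\gamma)\left(\frac\gamma{n-\gamma}+\frac{n-2\gamma}{n-\gamma}\,\frac{\lambda_\ell}{\lambda_\ell+m_\gamma}\right)\quad(\ell\geq1).
\end{equation}
The kernel $x\cdot y$ acts only in degree one. Dividing \eqref{eq:shifted} by $\gamma$ and letting $\gamma\to0$, we therefore see that $-(x\cdot y)\log(1-x\cdot y)$ has the eigenvalues
\begin{equation}\label{eq:shiftedlog}
\frac1n\quad(\ell=0),
\qquad
b_\ell(0)\,\frac{\lambda_\ell}{\lambda_\ell+m_0}\quad(\ell\geq2).
\end{equation}

Let $F(x\cdot y)$ be any of these kernels, with eigenvalues $\widehat F_\ell$, and let $f$ be a finite nonnegative measure with $\iint|F|\,df\,df<\infty$. Then
\begin{equation}\label{eq:parseval}
\iint F(x\cdot y)\,df(x)\,df(y)=\sum_{\ell\geq0}\widehat F_\ell\,\|P_\ell f\|_2^2 ,
\end{equation}
and the series converges absolutely. Indeed, $F$ is bounded on $[-1,0]$ and, up to a sign and a polynomial, it is a power series with nonnegative coefficients. Moreover, each kernel $(x\cdot y)^j$ has nonnegative eigenvalues. Thus \eqref{eq:parseval} follows by considering $F(\vartheta\,x\cdot y)$ and letting $\vartheta\nearrow1$, with dominated convergence on the left and monotone convergence on the right.

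\subsection{Measures on the light cone}

We call a probability measure $\nu$ on $\cC$ \emph{admissible} if $N_\beta(\nu)<\infty$ and $N_\alpha(\nu)>0$. It suffices to prove Theorem \ref{main2} for such measures. By the \emph{projection} of a measure on $\cC$ we mean its image under $X\mapsto x$.

Let $\nu$ be admissible. Its projection has no atoms, since otherwise $\langle X,Y\rangle$ would vanish on a set of positive measure. Moreover,
\begin{equation}\label{eq:integrable}
\int\left(r^{-\alpha}+r^{-\beta}\right)d\nu<\infty
\qquad\text{and, if }\alpha=0,\qquad
\int|\log r|\,d\nu<\infty .
\end{equation}
In fact, $1-x\cdot y\leq2$ shows that $r^{-\beta}$ is integrable. This also controls $r^{-\alpha}$ for $\alpha>0$, as well as $(\log r)_-$. Since there are no atoms, there is a $c>0$ such that, for every $x$, the set $\{Y: r'\geq c,\ 1-x\cdot y\geq c\}$ has measure at least $c$. On this set $\langle X,Y\rangle\geq c^2r$. So $N_\alpha(\nu)>0$ gives the integrability of $r^{-\alpha}$ if $\alpha<0$, and of $(\log r)_+$ if $\alpha=0$.

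To treat all signs of $\alpha$ together, we use the increasing functions
$$
e_\gamma(z):=\frac{z^\gamma-1}\gamma\quad(\gamma\neq0),
\qquad
e_0(z):=\log z .
$$
For $\gamma\in\{\alpha,\beta\}$ we define
$$
E_\gamma(X,Y):=e_\gamma\!\left(\frac1{N_\gamma(\nu)\,\langle X,Y\rangle}\right),
\qquad\text{so that}\qquad
\iint E_\gamma\,d\nu\,d\nu=0 .
$$
Let $f_\gamma$ be the projection of $M_\gamma(\nu)^{-\gamma/2}r^{-\gamma}\nu$, and set
$$
q_\ell^\gamma:=b_\ell(\gamma)\,\|P_\ell f_\gamma\|_2^2\geq0\quad(\ell\geq1),
\qquad
\overline x:=\int x\,d\nu\in\R^{n+1}.
$$
Finally, for $\tau>0$ let $\nu_\tau$ be the measure obtained from $\nu$ by applying the heat semigroup $e^{\tau\Delta}$ in the variable $x$, with $r$ kept fixed.

\begin{lemma}\label{spectral}
Let $\nu$ be admissible and $\gamma\in\{\alpha,\beta\}$. Then $\sum_\ell q_\ell^\gamma<\infty$, the kernel $E_\gamma$ is integrable with respect to $(\nu+\nu_\tau)\otimes(\nu+\nu_\tau)$, and
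\begin{equation}\label{eq:heat}
\iint E_\gamma\,d\nu\,d\nu_\tau=-\sum_{\ell\geq1}q_\ell^\gamma\left(1-e^{-\tau\lambda_\ell}\right).
\end{equation}
Moreover,
\begin{equation}\label{eq:coordinates}
(n-\gamma)^2\iint E_\gamma\ x\cdot y\,d\nu\,d\nu=n-\gamma+D_\gamma-\frac{(n-\gamma)^2}\gamma\,|\overline x|^2 ,
\end{equation}
where
$$
D_\gamma:=(n-\gamma)(n-2\gamma)\sum_{\ell\geq1}q_\ell^\gamma\,\frac{\lambda_\ell}{\lambda_\ell+m_\gamma}.
$$
If $\gamma=0$, then \eqref{eq:coordinates} is asserted only for $\overline x=0$, and the last term in \eqref{eq:coordinates} and the term $\ell=1$ in $D_0$ are to be omitted.
\end{lemma}

\begin{proof}
First let $\gamma\neq0$. Then
$$
1+\gamma E_\gamma(X,Y)=M_\gamma(\nu)^{-\gamma}(rr')^{-\gamma}\,c_\gamma^{-1}(1-x\cdot y)^{-\gamma}.
$$
Integrating and using \eqref{eq:parseval}, we get
\begin{equation}\label{eq:normalization}
\sum_{\ell\geq0}\kappa_\ell(\gamma)\|P_\ell f_\gamma\|_2^2=1 ,
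\end{equation}
and in particular $\sum_\ell q^\gamma_\ell<\infty$. The projection of $M_\gamma(\nu)^{-\gamma/2}r^{-\gamma}\nu_\tau$ is the smooth function $e^{\tau\Delta}f_\gamma$. This gives the integrability and
$$
1+\gamma\iint E_\gamma\,d\nu\,d\nu_\tau=\sum_{\ell\geq0}\kappa_\ell(\gamma)\,e^{-\tau\lambda_\ell}\|P_\ell f_\gamma\|_2^2 .
$$
Subtracting \eqref{eq:normalization} proves \eqref{eq:heat}. Similarly, \eqref{eq:shifted} and \eqref{eq:normalization} give
$$
|\overline x|^2+\gamma\iint E_\gamma\ x\cdot y\,d\nu\,d\nu=\frac\gamma{n-\gamma}+\gamma\,\frac{n-2\gamma}{n-\gamma}\sum_{\ell\geq1}q_\ell^\gamma\,\frac{\lambda_\ell}{\lambda_\ell+m_\gamma},
$$
which is \eqref{eq:coordinates}.

For $\gamma=0$ we have
$$
E_0(X,Y)=-\log(1-x\cdot y)-\log r-\log r'-\log N_0(\nu),
$$
and each term is integrable by \eqref{eq:integrable}. The last three terms have the same integral against $\nu\otimes\nu_\tau$ as against $\nu\otimes\nu$, so \eqref{eq:heat} follows from \eqref{eq:parseval}. If $\overline x=0$, these three terms do not contribute to \eqref{eq:coordinates}, and $P_1f_0=0$. The claim then follows from \eqref{eq:shiftedlog}.
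\end{proof}

\subsection{Center of mass}

The quantities $N_\gamma$ are Lorentz invariant. We use this freedom as follows.

\begin{lemma}\label{center}
Let $\nu$ be admissible. After a Lorentz transformation one has $\overline x=0$ if $\alpha\geq0$, and $P_1f_\alpha=0$ if $\alpha\leq0$.
\end{lemma}

\begin{proof}
For $\alpha=0$ the two conditions are the same. On the hyperboloid of vectors $Z=(\cosh d,(\sinh d)\,e)$, with $d\geq0$ and $e\in\Sph^n$, consider
$$
G(Z):=\int\log\frac{\langle Z,X\rangle}r\,d\nu\quad(\alpha\geq0),
\qquad
G(Z):=\int\langle Z,X\rangle^{-\alpha}\,d\nu\quad(\alpha<0).
$$
This function is smooth by \eqref{eq:integrable}. We have
$$
\langle Z,X\rangle/r\geq\max\{e^{-d},\,(\sinh d)(1-e\cdot x)\}.
$$
Since the projection of $\nu$ has no atoms, there is a $c>0$ such that $\nu\{1-e\cdot x<c\}\leq\frac14$ for all $e$. It follows that $G(Z)\to\infty$ as $d\to\infty$, so $G$ has a minimum point.

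We apply a Lorentz transformation that maps this point to $(1,0)$. The function $G$ associated with the transformed measure is then minimal at $(1,0)$; for $\alpha\geq0$ this uses that changing the denominator $r$ only adds a constant. The vanishing of its gradient says that $\int x\,d\nu=0$ if $\alpha\geq0$, and that $\int x\,r^{-\alpha}\,d\nu=0$ if $\alpha<0$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

In this section we take Theorem \ref{main2} for granted. We use it with
$$
\alpha=\tfrac n2-s,\qquad\beta=\tfrac n2-t .
$$

\subsection{Sobolev inequalities for general measures}

\begin{proposition}\label{measures}
Let $n,s,t$ be as in Theorem \ref{main1}. Let $\mu\neq0$ be a finite nonnegative measure on $\Sph^n$ with
$$
I[\mu]:=c_\beta^{-1}\iint(1-x\cdot y)^{-\beta}\,d\mu\,d\mu<\infty .
$$
Then, for every metric $g=\rho^2g_0$, inequality \eqref{eq:main} holds with $\cQ_t[g]$ replaced by
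$$
W:=\frac{\left(\int\rho^\beta\,d\mu\right)^2}{I[\mu]} .
$$
If equality holds, then $\rho(x)=c/(1-\zeta\cdot x)$ with $c>0$ and $|\zeta|<1$.
\end{proposition}

\begin{proof}
Let $\nu$ be the image of the probability measure $\rho^\beta\mu/\int\rho^\beta d\mu$ under $x\mapsto\rho(x)(1,x)$. Then $M_\beta(\nu)^\beta=1/W$. Since $\nu$ has compact support, it is admissible. Let $f$ be the projection of $r^{-\alpha}\nu$.

Suppose first that $\alpha\neq0$, and let
$$
a[u,v]:=\sum_{\ell\geq0}\kappa_\ell(\alpha)^{-1}\int(P_\ell u)(P_\ell v)\,d\sigma,
\qquad u,v\in H^s(\Sph^n).
$$
Take $u=\rho^\alpha$ and $v=K_\alpha f$. By \eqref{eq:inverse} and \eqref{eq:parseval}, we have $v\in H^s(\Sph^n)$ and
$$
a[u,u]=\cQ_s[g],\qquad a[u,v]=\int u\,df=1,\qquad a[v,v]=M_\alpha(\nu)^\alpha>0 .
$$
Therefore $z:=u-M_\alpha(\nu)^{-\alpha}v$ satisfies $a[z,v]=0$ and
$$
\cQ_s[g]=M_\alpha(\nu)^{-\alpha}+a[z,z].
$$
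If $\alpha>0$, the form $a$ is positive. Hence, by Theorem \ref{main2},
$$
\cQ_s[g]\geq M_\alpha(\nu)^{-\alpha}\geq M_\beta(\nu)^{-\alpha}=W^{\alpha/\beta}.
$$
If $\alpha<0$, then $\kappa_\ell(\alpha)<0$ for all $\ell\geq1$, so $a$ is not positive definite on any plane. Since $a[v,v]>0$ and $a[z,v]=0$, this forces $a[z,z]\leq0$. Hence
$$
\cQ_s[g]\leq M_\alpha(\nu)^{-\alpha}\leq M_\beta(\nu)^{-\alpha}=W^{\alpha/\beta}.
$$

Now let $\alpha=0$ and $w=\log\rho$. By \eqref{eq:parseval} and completing the square in each degree,
\begin{align*}
-\log M_0(\nu)&=2\int w\,df-\sum_{\ell\geq1}b_\ell(0)\|P_\ell f\|_2^2\\
&\leq2\int w\,d\sigma+\sum_{\ell\geq1}\frac{\|P_\ell w\|_2^2}{b_\ell(0)}=\cB[g].
\end{align*}
By Theorem \ref{main2}, the left side is at least $\beta^{-1}\log W$.

In each case, equality implies $M_\alpha(\nu)=M_\beta(\nu)$. By Theorem \ref{main2}, the support of $\nu$ is then a full section $\{X\in\cC:\langle Z,X\rangle=1\}$ with $Z$ timelike. This support lies in the graph of $\rho$, so $\rho$ has the stated form.
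\end{proof}

\subsection{Proof of Theorem \ref{main1}}

By \eqref{eq:inverse} and the assumption,
$$
\mu:=(K_\beta^{-1}\rho^\beta)\,\sigma=Q_{2t,g}\,\rho^{n-\beta}\sigma
$$
is a nonnegative measure. It satisfies $I[\mu]=\int\rho^\beta\,d\mu=\cQ_t[g]>0$, so $W=\cQ_t[g]$. Proposition \ref{measures} now gives the inequality and the necessary condition for equality.

Conversely, if $\rho=c/(1-\zeta\cdot x)$, then $g$ is a constant multiple of the pullback of $g_0$ by a conformal diffeomorphism. The functionals $\cQ_s$ and $\cB$ are invariant under such pullbacks \cite{Be,FrKoTa}, and \eqref{eq:main} is an equality for constant $\rho$. \qed

\subsection{The sign assumption}\label{sec:sign}

Let $t<s<\frac n2$, and suppose that $\theta:=\frac{n-2t}{n-2s}$ is not an integer and that $t\geq2\theta+\frac12$. This is the case, for instance, if $(s,t)=(4,3)$ and $n\geq16$. Define $g_\epsilon=\rho_\epsilon^2g_0$ by $\rho_\epsilon^\alpha=x_{n+1}^2+\epsilon$. Then $\cQ_s[g_\epsilon]$ stays bounded as $\epsilon\to0$. On the other hand, $\rho_\epsilon^\beta$ converges uniformly to $|x_{n+1}|^{2\theta}$, which does not belong to $H^t(\Sph^n)$. By lower semicontinuity, $\cQ_t[g_\epsilon]\to\infty$. So without a sign assumption \eqref{eq:main} fails for these pairs, even with a worse constant.

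\section{Proof of Theorem \ref{main2}}

Let
$$
S:=\sup\left\{\frac{N_\alpha(\nu)}{N_\beta(\nu)}:\ \nu\text{ admissible}\right\}.
$$
By Jensen's inequality, $0<S\leq1$. We show that the supremum is attained, and then that every maximizer is round.

\subsection{Existence of a maximizer}

\begin{proposition}\label{existence}
The supremum $S$ is attained.
\end{proposition}

\begin{proof}
We abbreviate $k=\langle X,Y\rangle$. Let $(\nu_j)$ be a maximizing sequence. After dilations, we may assume that $N_\beta(\nu_j)=1$ and $N_\alpha(\nu_j)\to S$. Then
\begin{equation}\label{eq:smallk}
\nu_j\otimes\nu_j\{k\leq\epsilon\}\leq\epsilon^\beta\qquad\text{for all }\epsilon>0 .
\end{equation}

\emph{Step 1. A nonzero limit.} Let $\gamma=\max\{\alpha,\beta/2\}$. By H\"older's inequality, for every $R>0$,
$$
N_\alpha(\nu_j)^\gamma\leq\iint k^{-\gamma}\,d\nu_j\,d\nu_j\leq R^{-\gamma}+\left(\nu_j\otimes\nu_j\{k\leq R\}\right)^{1-\gamma/\beta}.
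$$
So there are $R,\delta>0$ with $\nu_j\otimes\nu_j\{k\leq R\}\geq\delta$ for all large $j$. By the Cauchy--Schwarz inequality,
$$
\iint\nu_j\left\{Y:\ \langle X,Y\rangle\leq R,\ \langle\widetilde X,Y\rangle\leq R\right\}d\nu_j(X)\,d\nu_j(\widetilde X)\geq\delta^2 .
$$
Choose $\epsilon$ with $\epsilon^\beta=\delta^2/2$. By \eqref{eq:smallk}, there is a pair $X,\widetilde X$ with $\langle X,\widetilde X\rangle>\epsilon$ for which the integrand is at least $\delta^2/2$. The vector $Z=X+\widetilde X$ satisfies $\langle Z,Z\rangle>2\epsilon$. After a Lorentz transformation that makes $Z$ a multiple of $(1,0)$, we therefore have
$$
\nu_j\{r\leq2R/\sqrt{2\epsilon}\}\geq\delta^2/2 .
$$
Moreover, \eqref{eq:smallk} gives $\nu_j\{r\leq\eta\}^2\leq(2\eta^2)^\beta$ for all $\eta>0$, so no mass is lost at the vertex. Thus a subsequence of $(\nu_j)$ converges vaguely on $\cC$ to a measure $\nu$ of mass $p\in(0,1]$. By lower semicontinuity,
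$$
\iint k^{-\beta}\,d\nu\,d\nu\leq1 .
$$
In particular, the projection of $\nu$ has no atoms.

\emph{Step 2. Splitting.} Choose $R_j\to\infty$ so slowly that the restrictions $\nu_j'$ of $\nu_j$ to $\{r\leq R_j\}$ converge weakly to $\nu$. Let $\nu_j''=\nu_j-\nu_j'$. We claim that
\begin{equation}\label{eq:cross}
\nu_j'\otimes\nu_j''\{k\leq T\}\to0\qquad\text{for every }T>0 .
\end{equation}
Indeed, if $r\geq\eta$, $r'>R_j$ and $k\leq T$, then $1-x\cdot y\leq T/(\eta R_j)$. The projections of the $\nu_j'$ converge weakly to a measure without atoms. So the $\nu_j'$-measure of this cap tends to zero, uniformly in $y$. Since $\nu_j\{r<\eta\}$ is uniformly small for small $\eta$, the claim follows.

\emph{Step 3. The case $\alpha>0$.} By \eqref{eq:cross} and H\"older's inequality, as in Step 1, we have $\iint k^{-\alpha}\,d\nu_j'\,d\nu_j''\to0$. The definition of $S$ implies that, for every finite nonnegative measure $\pi$ on $\cC$,
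$$
\iint k^{-\alpha}\,d\pi\,d\pi\leq S^\alpha\,\pi(\cC)^{2(1-\alpha/\beta)}\left(\iint k^{-\beta}\,d\pi\,d\pi\right)^{\alpha/\beta}.
$$
We apply this to $\nu_j'$ and $\nu_j''$, whose $\beta$-energies add up to at most one. Adding the two bounds and using H\"older's inequality for sums, we obtain in the limit
$$
S^\alpha\leq S^\alpha\left(p^2+(1-p)^2\right)^{1-\alpha/\beta}.
$$
Hence $p=1$ and $\nu_j\to\nu$ weakly. Since $\alpha<\beta$, the function $k^{-\alpha}$ is uniformly integrable with respect to the measures $\nu_j\otimes\nu_j$. Thus $N_\alpha(\nu)=S$. As $N_\beta(\nu)\leq1$, the measure $\nu$ is a maximizer.

\emph{Step 4. The case $\alpha\leq0$.} The function $(\log k)_-$ is uniformly integrable with respect to the measures $\nu_j\otimes\nu_j$. If $p<1$, then \eqref{eq:cross} implies $\iint(\log k)_+\,d\nu_j\,d\nu_j\to\infty$. This gives $N_\alpha(\nu_j)\leq N_0(\nu_j)\to0$, a contradiction. So again $p=1$ and $\nu_j\to\nu$ weakly. The integrals of $k^{|\alpha|}$ and of $(\log k)_+$ are lower semicontinuous under weak convergence. Therefore $N_\alpha(\nu)\geq S$, and $\nu$ is a maximizer.
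\end{proof}

\subsection{First and second variation}

\begin{proposition}\label{variation}
Let $\nu$ be a maximizer for $S$. Then:
\begin{enumerate}
\item[(a)] For all $\tau>0$,
$$
\sum_{\ell\geq1}q_\ell^\beta\left(1-e^{-\tau\lambda_\ell}\right)\leq\sum_{\ell\geq1}q_\ell^\alpha\left(1-e^{-\tau\lambda_\ell}\right).
$$
\item[(b)] For $\gamma\in\{\alpha,\beta\}$, the potential $V_\gamma(X):=\int E_\gamma(X,Y)\,d\nu(Y)$ vanishes $\nu$-almost everywhere.
\item[(c)] One has
\begin{align*}
&(n-\alpha)^2\iint E_\alpha\ x\cdot y\,d\nu\,d\nu\\
&\qquad\leq(n-\beta)^2\iint E_\beta\ x\cdot y\,d\nu\,d\nu+(\beta-\alpha)\left(1-|\overline x|^2\right).
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Throughout, the kernels $E_\gamma$ are those of the fixed measure $\nu$. For a competitor $\nu^\epsilon$, put
$$
J_\gamma(\epsilon):=\iint E_\gamma\,d\nu^\epsilon\,d\nu^\epsilon=e_\gamma\!\left(\frac{N_\gamma(\nu^\epsilon)}{N_\gamma(\nu)}\right).
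$$
Since $e_\gamma(1)=0$ and $e_\gamma'(1)=1$, the maximality of $\nu$ implies
\begin{equation}\label{eq:maximality}
J_\alpha(\epsilon)\leq J_\beta(\epsilon)+O\!\left(J_\beta(\epsilon)^2\right)
\end{equation}
as $J_\beta(\epsilon)\to0$.

\emph{Step 1.} Take $\nu^\epsilon=(1-\epsilon)\nu+\epsilon\nu_\tau$ with $0<\epsilon<1$. By Lemma \ref{spectral}, this measure is admissible and
$$
J_\gamma(\epsilon)=2\epsilon\iint E_\gamma\,d\nu\,d\nu_\tau+O(\epsilon^2).
$$
So (a) follows from \eqref{eq:maximality} and \eqref{eq:heat}.

\emph{Step 2.} Let $h$ and $\xi$ be bounded Borel functions on $\cC$ with $\int h\,d\nu=0$. For small $\epsilon$ of either sign, let $\nu^\epsilon$ be the image of $(1+\epsilon h)\nu$ under $X\mapsto e^{-\epsilon\xi(X)}X$. We have $e_\gamma(e^wz)=e_\gamma(z)+(1+\gamma e_\gamma(z))\,e_\gamma(e^w)$ and $e_\gamma(e^w)=w+\frac\gamma2w^2+O(w^3)$. Hence, with $\Xi=\xi(X)+\xi(Y)$,
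\begin{align}
J_\gamma(\epsilon)=\iint&\left(E_\gamma+(1+\gamma E_\gamma)\left(\epsilon\,\Xi+\tfrac\gamma2\epsilon^2\Xi^2\right)\right)\notag\\
&\times(1+\epsilon h(X))(1+\epsilon h(Y))\,d\nu\,d\nu+O(\epsilon^3).\label{eq:expansion}
\end{align}
The coefficient of $\epsilon$ is
$$
2\int hV_\gamma\,d\nu+2\int\xi\,(1+\gamma V_\gamma)\,d\nu .
$$
By \eqref{eq:maximality}, it is the same for $\gamma=\alpha$ and $\gamma=\beta$. Both potentials have mean zero, so varying $h$ gives $V_\alpha=V_\beta$ almost everywhere. Varying $\xi$ gives $\alpha V_\alpha=\beta V_\beta$ almost everywhere. This proves (b).

\emph{Step 3.} Assume in addition that $\int\xi\,d\nu=0$, and write
$$
E_\gamma[\phi]:=\iint E_\gamma(X,Y)\,\phi(X)\,\phi(Y)\,d\nu\,d\nu .
$$
By (b), the expansion \eqref{eq:expansion} becomes
$$
J_\gamma(\epsilon)=\epsilon^2\left(E_\gamma[h+\gamma\xi]+2\int h\xi\,d\nu+\gamma\int\xi^2\,d\nu\right)+O(\epsilon^3).
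$$
Thus \eqref{eq:maximality} gives
$$
E_\alpha[h+\alpha\xi]\leq E_\beta[h+\beta\xi]+(\beta-\alpha)\int\xi^2\,d\nu .
$$
We choose $h=n(x_i-\overline x_i)$ and $\xi=-(x_i-\overline x_i)$, so that $h+\gamma\xi=(n-\gamma)(x_i-\overline x_i)$. By (b), $E_\gamma[x_i-\overline x_i]=E_\gamma[x_i]$. Summing over $i=1,\ldots,n+1$ proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Let $\nu$ be any maximizer for $S$; one exists by Proposition \ref{existence}. After a Lorentz transformation, we may assume that it is normalized as in Lemma \ref{center}.

We insert \eqref{eq:coordinates} into Proposition \ref{variation}(c). The constant terms cancel, and we obtain
$$
D_\alpha-\frac{(n-\alpha)^2}\alpha\,|\overline x|^2\leq D_\beta-\left(\frac{(n-\beta)^2}\beta+\beta-\alpha\right)|\overline x|^2 .
$$
If $\alpha\geq0$, then $\overline x=0$ and the terms containing $\overline x$ are absent. If $\alpha<0$, they can be discarded because of their signs. In all cases,
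\begin{equation}\label{eq:second}
D_\alpha\leq D_\beta .
\end{equation}

Next, we use Proposition \ref{variation}(a). Since $\beta\geq1$, we have $m_\beta\geq0$. If $m_\beta>0$, we integrate the inequality in (a) against $m_\beta e^{-m_\beta\tau}\,d\tau$ over $(0,\infty)$. If $m_\beta=0$, we let $\tau\to\infty$. The result is
\begin{equation}\label{eq:first}
D_\beta\leq(n-\beta)(n-2\beta)\sum_{\ell\geq1}q_\ell^\alpha\,\frac{\lambda_\ell}{\lambda_\ell+m_\beta}.
\end{equation}

Let $\ell_0=1$ if $\alpha>0$, and $\ell_0=2$ if $\alpha\leq0$. In the second case $q_1^\alpha=0$ by our normalization. Combining \eqref{eq:second} and \eqref{eq:first}, we find
$$
\sum_{\ell\geq\ell_0}q_\ell^\alpha\,\lambda_\ell\left(\frac{(n-\alpha)(n-2\alpha)}{\lambda_\ell+m_\alpha}-\frac{(n-\beta)(n-2\beta)}{\lambda_\ell+m_\beta}\right)\leq0 .
$$
Here $(n-\alpha)(n-2\alpha)>(n-\beta)(n-2\beta)>0$. Moreover, $m_\gamma$ is increasing for $\gamma<\frac n2$ and $\alpha>-1$. So, for $\ell\geq\ell_0$,
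$$
0<(\ell+\alpha-1)(\ell+n-\alpha)=\lambda_\ell+m_\alpha<\lambda_\ell+m_\beta .
$$
Thus every bracket in the sum is strictly positive, and $q_\ell^\alpha=0$ for all $\ell\geq1$. Since $b_\ell(\alpha)>0$, the measure $f_\alpha$ is a multiple of $\sigma$.

It follows that $V_\alpha(X)=e_\alpha(C/r)$ for some constant $C>0$. By Proposition \ref{variation}(b), $r=C$ almost everywhere with respect to $\nu$. Hence the projection of $\nu$ is $\sigma$, and $\nu$ is a dilate of $\sigma$.

We conclude that $S=N_\alpha(\sigma)/N_\beta(\sigma)$, which is \eqref{eq:moments}, and that every maximizer is the image of $\sigma$ under a Lorentz transformation and a dilation. Conversely, all these images give equality, because $N_\alpha/N_\beta$ is invariant under both operations. \qed

\begin{thebibliography}{99}

\bibitem{Be} W.~Beckner, \textit{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}. Ann. of Math. (2) \textbf{138} (1993), no.~1, 213--242.

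\bibitem{CaLo} E.~Carlen, M.~Loss, \textit{Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $\Sph^n$}. Geom. Funct. Anal. \textbf{2} (1992), no.~1, 90--104.

\bibitem{DoZh} J.~Dou, M.~Zhu, \textit{Reversed Hardy--Littlewood--Sobolev inequality}. Int. Math. Res. Not. IMRN 2015, no.~19, 9696--9726.

\bibitem{FrGeWaWe} R.~L.~Frank, Y.~Ge, G.~Wang, W.~Wei, \textit{A new sharp Sobolev inequality between the $Q$-curvature and the scalar curvature on Euclidean space}. Preprint (2026), arXiv:2610.39659.

\bibitem{FrKoTa} R.~L.~Frank, T.~K\"onig, H.~Tang, \textit{Reverse conformally invariant Sobolev inequalities on the sphere}. J. Funct. Anal. \textbf{282} (2022), no.~4, 109339.

\bibitem{FrLi} R.~L.~Frank, E.~H.~Lieb, \textit{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}. Spectral theory, function spaces and inequalities, 55--67, Oper. Theory Adv. Appl. \textbf{219}, Birkh\"auser, Basel, 2012.

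\bibitem{GeWaWe} Y.~Ge, G.~Wang, W.~Wei, \textit{A Yamabe problem for the quotient between the $Q$ curvature and the scalar curvature}. Preprint (2026), arXiv:2603.15074.

\bibitem{GoYaZh} R.~Gong, Q.~Yang, S.~Zhang, \textit{A simple proof of reverse Sobolev inequalities on the sphere and Sobolev trace inequalities on the unit ball}. Preprint (2025).

\bibitem{GrJeMaSp} C.~R.~Graham, R.~Jenne, L.~J.~Mason, G.~A.~J.~Sparling, \textit{Conformally invariant powers of the Laplacian. I. Existence}. J. London Math. Soc. (2) \textbf{46} (1992), no.~3, 557--565.

\bibitem{GuWa} P.~Guan, G.~Wang, \textit{Geometric inequalities on locally conformally flat manifolds}. Duke Math. J. \textbf{124} (2004), no.~1, 177--212.

\bibitem{He} J.~Hersch, \textit{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}. C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

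\bibitem{Li} E.~H.~Lieb, \textit{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}. Ann. of Math. (2) \textbf{118} (1983), no.~2, 349--374.

\bibitem{Lio} P.-L.~Lions, \textit{The concentration-compactness principle in the calculus of variations. The limit case. I}. Rev. Mat. Iberoamericana \textbf{1} (1985), no.~1, 145--201.

\end{thebibliography}

\end{document}
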